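\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\cov}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1.}}

\title{Optimal sparsification for sums of powers of norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p\ge1$ and let $N_1,\ldots,N_m$ be arbitrary semi-norms on $\R^n$. We prove that $N_1^p+\cdots+N_m^p$ is approximated everywhere, within a factor $1\pm\e$, by a nonnegative combination of $O_p(n^{(p+1)/2}/\e^2)$ of its terms. For every $p\ge 1$, we prove a matching lower bound in the range $e^{-c\sqrt n}\le\e\le1/2$.

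In particular, the worst-case sparsity for sums of squared norms is $\Theta(n^{3/2}/\e^2)$. This gives a negative answer to the question of Jambulapati, Lee, Liu, and Sidford whether their uniform smoothness hypothesis can be removed. For $p=1$, where the order $n/\e^2$ was established earlier this year, a short barrier argument gives the explicit bound $(5+O(\e))\,n/\e^2$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix $p\ge1$ and semi-norms $N_1,\ldots,N_m$ on $\R^n$, and write
\[
   F(x):=N_1(x)^p+\cdots+N_m(x)^p .
\]
Weights $w_1,\ldots,w_m\ge0$ give an \emph{$s$-sparse $\e$-approximation} of $F$ if at most $s$ of them are non-zero and
\[
   \Big|F(x)-\sum_{i=1}^m w_iN_i(x)^p\Big|\le\e F(x),\qquad\forall x\in\R^n .
\]
Let $s_p(n,\e)$ be the least $s$ such that every such $F$, for every $m$, has an $s$-sparse $\e$-approximation. Cut sparsifiers of graphs and hypergraphs belong to the case $p=1$, and spectral sparsifiers to the case $p=2$.

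The main theorem of Jambulapati, Lee, Liu, and Sidford \cite{JLLS23} states that $s_1(n,\e)\lesssim\e^{-2}n\log(n/\e)(\log n)^{2.5}$. Reis and Rothvoss \cite{RR26} recently obtained $O(n/\e^2)$ terms for one-dimensional summands $N_i(x)=|\langle a_i,x\rangle|$. Basu, Brakensiek, Chen, Putterman, Reis, and Zhang \cite{BBC26} extended this to $s_1(n,\e)\lesssim n/\e^2$.

For $p>1$, even the exponent of $n$ was unknown. Up to logarithmic factors, \cite{JLLS23} obtain $n^{\max(1,p/2)}/\e^2$ terms when $F^{1/p}$ is uniformly smooth, and they ask whether this hypothesis is needed. For arbitrary semi-norms their results give $n^{2-1/p}/\e^2$ terms when $p\le2$, and (via John's theorem) $n^p/\e^2$ terms when $p>2$, again up to logarithms. The later improvements known to us concern structured summands: block norms \cite{MO25}, hyperedges \cite{LZ26}, and linear forms \cite{DK26}. We determine $s_p(n,\e)$ up to a constant factor for every $p$.

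\begin{theorem}\label{thm:main}
For every $p\ge1$ there are constants $c_p,C_p>0$ such that
\[
   s_p(n,\e)\le C_p\,\frac{n^{(p+1)/2}}{\e^2},\qquad \forall n\ge1,\ 0<\e<1,
\]
and
\[
   s_p(n,\e)\ge c_p\,\frac{n^{(p+1)/2}}{\e^2},\qquad \text{whenever } e^{-c\sqrt n}\le\e\le1/2 .
\]
Here $c>0$ is a universal constant.
\end{theorem}

Thus the upper bound of \cite{JLLS23} improves by a power of $n$ for every $p\notin\{1,2\}$. At $p=2$ their exponent is correct, and all the logarithms disappear. The lower bound needs some restriction on $\e$ in terms of $n$, since $s_p(1,\e)=1$.

\paragraph{Sums of norms}
At $p=1$, the order of the upper bound is that of \cite{BBC26}. We give a self-contained greedy proof with a small explicit constant.

\begin{theorem}\label{thm:one}
For all $n\ge1$ and $0<\e<1$, it holds that $s_1(n,\e)\le\big\lceil n\,(\sqrt5/\e+1/2)^2\big\rceil$.
\end{theorem}

For comparison, the theorem of Batson, Spielman, and Srivastava \cite{BSS12} uses $(4+o(1))n/\e^2$ terms, as $\e\to0$, for squares of linear forms. By passing to Lov\'asz extensions as in \cite{JLLS23}, the bound of Theorem~\ref{thm:one} also holds for sums of symmetric submodular functions on an $n$-element set that vanish at $\emptyset$.

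\paragraph{Smoothness cannot be dropped}
The lower bound in Theorem~\ref{thm:main} is the case $d=\lfloor\sqrt n\rfloor$ of the following result.

\begin{theorem}\label{thm:lower}
Let $p\ge1$, let $1\le d\le\sqrt n$ be an integer, and let $e^{-d/16000}\le\e\le1/2$. There are semi-norms $N_i(x)=\|A_ix\|_\infty$ on $\R^n$, each depending on at most $d$ coordinates and with $A_i$ having at most $4^d$ rows, such that every $\e$-approximation of $\sum_iN_i^p$ has $\Omega_p(nd^{p-1}/\e^2)$ non-zero weights.
\end{theorem}

Since $(p+1)/2>\max(1,p/2)$ for $p>1$, the question of \cite{JLLS23} has a negative answer for every $p>1$. There is a further consequence at $p=2$. For matrices with $k$ rows, \cite[Cor.~1.6]{JLLS23} sparsifies $\sum_i\|A_ix\|_\infty^2$ to $O(\e^{-2}\log(k)\,n\log(n/\e))$ terms. Theorem~\ref{thm:lower} shows that the factor $\log k$ is necessary for $\log k\le\sqrt n$. In the special case of hypergraphs, by contrast, it can be removed \cite{LZ26}.

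\paragraph{Open questions}
Our upper bounds are existence results. We do not know how to attain them in polynomial time, so the algorithmic part of \cite[Thm.~1.1]{JLLS23} is not improved here. Also, the constant $C_p$ given by our proof for $p>1$ grows as $p\downarrow1$, and we do not know whether one constant works on all of $[1,2]$.

\subsection{Where the exponent comes from}

The following sketch is for $1<p\le2$.

\paragraph{The extremal example}
Index the coordinates by the points of an affine plane of order $d=\sqrt n$. Choose $d^p$ lines $\ell$, and consider $\sum_\ell\|x_\ell\|_1^p$. If $x$ is a sign vector supported on one of these lines, then that line contributes $d^p$ and every other line contributes at most $1$. So each line carries a constant fraction of the sum on its own sign vectors. These vectors have about $d$ bits of entropy, which is enough to split the term of each line into $d/\e^2$ terms that cannot be sparsified. The total is $d^{p+1}/\e^2$.

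\paragraph{Two entropy estimates}
For the upper bound, let $B$ be the set of $x$ for which the average of $N_i(x)^p$ is at most $1$. In a chaining argument, resolving the values $N_i(x)$ to accuracy $\tau$ costs $\tau^pH(\tau)$ terms, where $H(\tau)$ is the metric entropy of $B$ at that scale. After setting aside a small fraction of the indices, we prove that $H(\tau)\lesssim n/\tau$ when $\tau$ is at least a small power of $n$.

This bound can then be fed back into itself. At accuracy $\tau$, each $N_i$ is determined by $e^{O(n/\tau)}$ linear functionals, so it can be replaced by an $\ell_s$ norm with $s\approx n/\tau$. Such a norm is uniformly smooth, and a second covering argument gives $H(\tau)\lesssim ns^{p-1}/\tau^p$. Altogether,
\[
   \tau^pH(\tau)\lesssim n\cdot\min(\tau,n/\tau)^{p-1}.
\]
The right side peaks at $\tau=\sqrt n$ and decays geometrically on both sides, so the sum over scales loses no logarithm.

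\paragraph{Choosing the noise}
Both estimates use the shift argument for dual Sudakov inequalities, in the form developed in \cite[\S3.1]{JLLS23}. That argument covers $B$ using a log-concave noise vector $\bm Z$, and loses a logarithm in passing from the individual $N_i(\bm Z)$ to their maximum. We choose the law of $\bm Z$ by a variational problem, in the spirit of Lewis weights, so that most $N_i(\bm Z)$ exceed $O(\tau)$ with polynomially small probability. No bound on the KLS constant is used.

\paragraph{The case $p=1$}
Here the geometric decay is lost, and we use the idea of \cite{RR26} that the volume of a Minkowski difference is convex in each weight separately. In place of their partial coloring argument, we use the logarithm of this volume as a barrier in the manner of \cite{BSS12}. The position of the barrier is optimized at each step, as in \cite{ALO15}.

\section{Preliminaries}

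We write $[m]=\{1,\ldots,m\}$, and $a\lesssim_p b$ when $a\le Cb$ for a constant $C$ depending only on $p$. Logarithms are natural. All the $N_i$ vanish on the subspace $\{F=0\}$. Hence, in proving upper bounds, we may restrict to its orthogonal complement and assume that $F^{1/p}$ is a norm.

\subsection{Covering numbers and chaining}

For a pseudometric $\rho$ on a set $T$, let $\cov(T,\rho,\tau)$ be the least number of closed balls of radius $\tau$, centered in $T$, that cover $T$. A semi-norm is identified with the pseudometric it induces. For the unit ball $B$ of a norm $N$ in dimension at most $n$, comparison of volumes gives
\begin{equation}\label{eq:volumetric}
   \cov(B,N,\tau)\le(1+2/\tau)^n .
\end{equation}
If $T\subseteq\R^k$ is bounded and contains $0$, and $\bm\sigma\in\{-1,1\}^k$ is uniformly random, then Dudley's inequality (see \cite[Ch.~11]{LT91}) states that
\begin{equation}\label{eq:dudley}
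   \E\sup_{a\in T}|\langle\bm\sigma,a\rangle|\lesssim\int_0^\infty\sqrt{\log\cov(T,\|\cdot\|_2,\tau)}\,d\tau .
\end{equation}

\subsection{Log-concavity, smoothness, and Lewis weights}

We use three known results.

\begin{lemma}[\cite{Bor74}]\label{lem:borell}
Let $\mu$ be a log-concave probability measure, and let $A$ be a closed symmetric convex set with $\mu(A)=a>0$. Then $1-\mu(tA)\le a\left(\frac{1-a}{a}\right)^{(t+1)/2}$ for all $t\ge1$.
\end{lemma}

\begin{lemma}[\cite{BCL94}]\label{lem:bcl}
For $s\ge2$ and $a,b\in\R^k$, it holds that
\[
   \tfrac12\left(\|a+b\|_s^2+\|a-b\|_s^2\right)\le\|a\|_s^2+(s-1)\|b\|_s^2 .
\]
\end{lemma}

\begin{lemma}[{\cite[\S4.1.1]{JLLS23}}, extending \cite{Lew78}]\label{lem:lewis}
For $p\ge1$ and semi-norms $N_1,\ldots,N_m$ on $\R^n$, there are numbers $\beta_i\ge0$ such that $\sum_i\beta_i\le n^{\max(1,p/2)}$ and $N_i(x)^p\le\beta_i\sum_jN_j(x)^p$ for all $i$ and $x$.
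\end{lemma}

\section{Sums of higher powers}

This section proves the upper bound of Theorem~\ref{thm:main} for $p>1$. Given semi-norms $M_1,\ldots,M_m$, an exponent $q\ge1$, and a set $I\subseteq[m]$, define the semi-norm
\[
   M_I(z):=\Big(\frac1m\sum_{i\in I}M_i(z)^q\Big)^{1/q}.
\]
It can only decrease when indices are removed from $I$.

\subsection{A dual Sudakov lemma}

\begin{lemma}\label{lem:sudakov}
Let $E$ be a Euclidean space with $\dim E\le n$, and let $T\subseteq E$ be bounded. Suppose that semi-norms $M_1,\ldots,M_m$ on $E$ and a function $\omega:\R_+\to\R_+$ satisfy
\begin{equation}\label{eq:omega}
   \frac{M_i(z+x)+M_i(z-x)}2\le M_i(z)+\omega(M_i(x))\qquad\text{whenever }M_i(z)\ge1 .
\end{equation}
Let $1<r\le2$, $q\ge1$, $0<\eta<1$, and $0<\delta\le1/4$. Then there is a set $I\subseteq[m]$ with $|I|\ge(1-\eta)m$ such that
\[
   \log\cov\Big(T,\,M_I,\,8+\frac{32q}{\log(1/\delta)}\Big)
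   \le3+\frac{2n}\eta\,\sup_{x\in T}\frac1m\sum_{i=1}^m\Big(\omega(M_i(x))+\frac{M_i(x)^r}\delta\Big).
\]
\end{lemma}

\begin{proof}
Put $\theta(u):=\max(u-1,0)^r$ and $\kappa:=n/(\eta m)$. Choose $\lambda>0$ so that $\lambda\|x\|_2^2\le1$ on $T$. For $t\in(0,1]^m$, define the even convex function
\[
   V_t(z):=\lambda\|z\|_2^2+\frac\kappa\delta\sum_{i=1}^m\theta(t_iM_i(z)).
\]

\emph{Choice of the measure.}
The integral $\int_Ee^{-V_t}$ is continuous in $t$ and bounded above. Therefore
\[
   t\mapsto\log\int_Ee^{-V_t(z)}\,dz+\kappa\sum_{i=1}^m\log t_i
\]
attains its maximum on $(0,1]^m$. Fix a maximizer $t$, write $V:=V_t$, and let $\bm Z$ have the law $\mu$ with density proportional to $e^{-V}$. Set
\[
   \bm u_i:=t_iM_i(\bm Z),\qquad b_i:=\frac\kappa\delta\,\E[\bm u_i\theta'(\bm u_i)]\ge0 .
\]
Since $\theta$ is continuously differentiable and the integrand has Gaussian decay, we may differentiate under the integral. The first-order conditions read
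\begin{equation}\label{eq:kkt}
   b_i\le\kappa\ \text{ for all } i,\qquad b_i=\kappa\ \text{ if }t_i<1 .
\end{equation}
Differentiating the identity $\int e^{-V(sz)}dz=s^{-\dim E}\int e^{-V(z)}dz$ at $s=1$ gives $2\lambda\E\|\bm Z\|_2^2+\sum_ib_i=\dim E$. Thus at most $n/\kappa=\eta m$ indices have $t_i<1$. We take $I:=\{i:t_i=1\}$.

\emph{The noise is small.}
Fix $i\in I$. Since $u\theta'(u)\ge1$ for $u\ge2$, \eqref{eq:kkt} gives $\Pr(M_i(\bm Z)>2)\le\delta$. As $\delta/(1-\delta)\le\sqrt\delta$, Lemma~\ref{lem:borell} yields
\[
   \Pr\big(M_i(\bm Z)>2+2s\big)\le\delta^{s/4},\qquad s\ge0 .
\]
A standard exponential random variable has $L_q$ norm at most $q$, so
\[
   \big(\E M_i(\bm Z)^q\big)^{1/q}\le A:=2+\frac{8q}{\log(1/\delta)} .
\]
Hence $\E M_I(\bm Z)^q\le A^q$. By Markov's inequality, the symmetric set $W:=\{z:M_I(z)\le2A\}$ has $\mu(W)\ge1/2$.

\emph{Shifting is cheap.}
For $x\in T$, let $\Delta_x(z):=\frac12(V(z+x)+V(z-x))-V(z)$, which is nonnegative by convexity. From $|\theta'(a)-\theta'(b)|\le r|a-b|^{r-1}$ we get
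\[
   \theta(u+h)\le\theta(u)+\theta'(u)h+|h|^r .
\]
Apply this with $u=t_iM_i(z)$ and $h_\pm=t_i(M_i(z\pm x)-M_i(z))$, noting that $|h_\pm|\le M_i(x)$. If $\theta'(u)\ne0$, then $M_i(z)\ge u>1$, and \eqref{eq:omega} gives $\frac12(h_++h_-)\le\omega(M_i(x))$. Using $\theta'(u)\le u\theta'(u)$ and \eqref{eq:kkt}, we obtain
\begin{equation}\label{eq:shiftcost}
   \E\Delta_x(\bm Z)\le1+\kappa\sum_{i=1}^m\Big(\omega(M_i(x))+\frac{M_i(x)^r}\delta\Big).
\end{equation}
By symmetry, $\mu(W+x)=\mu(W-x)$. The arithmetic--geometric mean inequality, followed by Jensen's inequality, now gives
\[
   \mu(W+x)\ge\int_We^{-\Delta_x}\,d\mu
   \ge\mu(W)\exp\big(-\E[\Delta_x(\bm Z)\mid\bm Z\in W]\big)
   \ge\tfrac12\exp\big(-2\E\Delta_x(\bm Z)\big).
\]

If $x_1,\ldots,x_K\in T$ have pairwise $M_I$-distances greater than $4A$, then the sets $W+x_k$ are disjoint. Therefore $\log K\le\log2+2\sup_{x\in T}\E\Delta_x(\bm Z)$. A maximal such collection covers $T$ at radius $4A$, and \eqref{eq:shiftcost} completes the proof.
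\end{proof}

\subsection{Entropy estimates}\label{sec:entropy}

For the rest of this section, fix $p>1$ and semi-norms $N_1,\ldots,N_m$ on a Euclidean space $E$ with $\dim E\le n$. Suppose that
\[
   N(x):=\Big(\frac1m\sum_{i=1}^mN_i(x)^p\Big)^{1/p}
\]
is a norm, and let $B$ be its unit ball. Because $n$ is only an upper bound on the dimension, we may assume that $n$ exceeds any given constant depending on $p$. Set
\[
   r:=\min(p,2),\qquad L:=n^{1/r},\qquad q:=\log n,\qquad\gamma:=\frac{r-1}{4r}.
\]
The semi-norms $N_I$ are formed with this value of $q$.

\begin{lemma}\label{lem:first}
Let $n^\gamma\le\tau\le L$ and $0<\eta<1$. There is a set $I\subseteq[m]$ with $|I|\ge(1-\eta)m$ such that
\[
   \log\cov(B,N_I,C\tau)\lesssim_p\frac n{\eta\tau},
\]
where $C$ depends only on $p$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sudakov} with $T=B$, $M_i=N_i/\tau$, $\omega(v)=v$, and $\delta=\tau^{1-r}$. Condition \eqref{eq:omega} is the triangle inequality. Since $\log(1/\delta)\ge\gamma(r-1)\log n$, we have $\delta\le1/4$, and the radius in that lemma is bounded in terms of $p$. For $x\in B$, the averages of $N_i(x)$ and of $N_i(x)^r$ are at most $1$. So the entropy is at most $3+4n/(\eta\tau)$, and the constant is absorbed because $\tau\le n$.
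\end{proof}

When $p\ge2$ we have $L=\sqrt n$, and Lemma~\ref{lem:first} is all we need. For $p<2$, the scales above $\sqrt n$ require a second estimate.

\begin{lemma}\label{lem:second}
Let $1<p<2$, $\sqrt n\le\tau\le L$, and $0<\eta<1$. There is a set $I\subseteq[m]$ with $|I|\ge(1-\eta)m$ such that
\[
   \log\cov(B,N_I,C\tau)\lesssim_p\frac1{\eta^2}\cdot\frac{n^p}{\tau^{2p-1}},
\]
where $C$ depends only on $p$.
\end{lemma}

\begin{proof}
Let $D:=n/\tau$, so that $D\ge n^{1-1/p}$. Lemma~\ref{lem:first} provides a set $I_1$ with $|I_1|\ge(1-\eta/2)m$, and a set $X\subseteq B$ with $\log|X|\lesssim_pD/\eta$ that covers $B$ in $N_{I_1}$ at radius $O_p(\tau)$.

For each $i\in[m]$ and $x,x'\in X$, the Hahn--Banach theorem gives a vector $y_{i,x,x'}$ such that
\[
   |\langle y_{i,x,x'},z\rangle|\le N_i(z)\quad\forall z\in E,
   \qquad\langle y_{i,x,x'},x-x'\rangle=N_i(x-x').
\]
Put $s:=\max(2,2\log|X|)\lesssim_pD/\eta$ and define
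\[
   M_i(z):=\frac1\tau\Big(\sum_{x,x'\in X}|\langle y_{i,x,x'},z\rangle|^s\Big)^{1/s}.
\]
Since $|X|^{2/s}\le e$, we have
\begin{equation}\label{eq:sandwich}
   \tau M_i(z)\le eN_i(z)\quad\forall z\in E,\qquad
   N_i(x-x')\le\tau M_i(x-x')\quad\forall x,x'\in X .
\end{equation}

If $M_i(z)\ge1$, then Lemma~\ref{lem:bcl} gives
\[
   \frac{M_i(z+x)+M_i(z-x)}2\le\sqrt{M_i(z)^2+sM_i(x)^2}\le M_i(z)+sM_i(x)^2 .
\]
The left side is also at most $M_i(z)+M_i(x)$. Since $\min(v,sv^2)\le v^{2-p}(sv^2)^{p-1}$, condition \eqref{eq:omega} holds with $\omega(v)=s^{p-1}v^p$.

Apply Lemma~\ref{lem:sudakov} to these $M_i$, with $T=X$, $r=p$, $\delta=D^{1-p}$, and $\eta/2$ in place of $\eta$. Again $\log(1/\delta)\gtrsim_p\log n$, so $\delta\le1/4$ and the radius is $O_p(1)$. Using the first part of \eqref{eq:sandwich}, we obtain a set $I_2$ with $|I_2|\ge(1-\eta/2)m$ and
\[
   \log\cov(X,M_{I_2},O_p(1))\lesssim_p1+\frac n\eta\cdot\frac{s^{p-1}+D^{p-1}}{\tau^p}
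   \lesssim_p\frac{nD^{p-1}}{\eta^2\tau^p}=\frac1{\eta^2}\cdot\frac{n^p}{\tau^{2p-1}} .
\]
Here the additive constant is absorbed because $\tau^p\le n$ and $D\ge1$.

The centers of this cover lie in $X$. By the second part of \eqref{eq:sandwich}, they cover $X$ in $N_{I_2}$ at radius $O_p(\tau)$. Hence they cover $B$ in $N_{I_1\cap I_2}$ at radius $O_p(\tau)$, and we take $I=I_1\cap I_2$.
\end{proof}

To use these estimates in \eqref{eq:dudley}, we compare $N_I$ with the distance
\[
   \rho_I(x,y):=\Big(\frac1m\sum_{i\in I}\big(N_i(x)^p-N_i(y)^p\big)^2\Big)^{1/2}.
\]

\begin{lemma}\label{lem:distance}
Suppose that $N_i\le4L$ on $B$ for every $i\in I$. Then for all $x,y\in B$,
\[
   \rho_I(x,y)^2\lesssim_pL^{p-r}N_I(x-y)^r .
\]
\end{lemma}

\begin{proof}
For $i\in I$, let $a_i:=\max(N_i(x),N_i(y))\le4L$, and note that $\frac1m\sum_{i\in I}a_i^p\le2$. The mean value theorem and the bound $|N_i(x)-N_i(y)|\le\min(a_i,N_i(x-y))$ give
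\[
   \big(N_i(x)^p-N_i(y)^p\big)^2\le p^2N_i(x-y)^ra_i^{2p-r}\le p^2(4L)^{p-r}N_i(x-y)^ra_i^p .
\]
We may assume $q\ge4$. By H\"older's inequality with exponents $q/r$ and $q/(q-r)$,
\[
   \frac1m\sum_{i\in I}N_i(x-y)^ra_i^p
   \le N_I(x-y)^r\Big(\frac1m\sum_{i\in I}a_i^{pq/(q-r)}\Big)^{1-r/q}
   \le2\,(4L)^{pr/q}N_I(x-y)^r .
\]
Finally, $L^{pr/q}=n^{p/\log n}=e^p$.
\end{proof}

\subsection{Sparsification}

We remain in the setting of Section~\ref{sec:entropy}.

\begin{lemma}\label{lem:signs}
There is a set $I\subseteq[m]$ with $|I|\ge m/2$ such that, for independent uniform signs $\bm\sigma_i$,
\[
   \E\sup_{x\in B}\Big|\frac1m\sum_{i\in I}\bm\sigma_iN_i(x)^p\Big|\lesssim_p\Big(\frac{n^{(p+1)/2}}m\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lewis} and Markov's inequality, all but at most $m/4$ indices satisfy $m\beta_i\le4L^p$. For these indices, $N_i\le4L$ on $B$. Discard the others.

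For $j\in\mathbb Z$, put $\tau_j:=2^j\sqrt n$ and $\eta_j:=\frac1{20}(1+|j|)^{-2}$, so that $\sum_j\eta_j<1/4$. For each $j$ with $n^\gamma\le\tau_j\le L$, apply Lemma~\ref{lem:first} if $j\le0$, and Lemma~\ref{lem:second} if $j>0$, with parameters $\tau_j$ and $\eta_j$. (The second case occurs only for $p<2$.) Discard every index that is missing from one of the resulting sets. The set $I$ of remaining indices has $|I|\ge m/2$.

Let $C\ge4$ be at least the constants in those two lemmas, and put $H_j:=\log\cov(B,N_I,C\tau_j)$. By Lemma~\ref{lem:distance}, $B$ is covered by $e^{H_j}$ balls of $\rho_I$-radius $O_p(L^{(p-r)/2}\tau_j^{r/2})$. Therefore \eqref{eq:dudley} gives
\begin{equation}\label{eq:chain}
   \E\sup_{x\in B}\Big|\frac1m\sum_{i\in I}\bm\sigma_iN_i(x)^p\Big|
   \lesssim_p\Big(\frac{L^{p-r}}m\Big)^{1/2}\sum_{j\in\mathbb Z}\sqrt{\tau_j^rH_j}\,.
\end{equation}
We split the sum into three ranges.

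If $\tau_j>L$, then $H_j=0$, because $N_I\le4L$ on $B$.

If $n^\gamma\le\tau_j\le L$, then Lemmas~\ref{lem:first} and~\ref{lem:second} give
\[
   \tau_j^rH_j\lesssim_p\eta_j^{-2}\,n\min(\tau_j,n/\tau_j)^{r-1}=\eta_j^{-2}\,2^{-(r-1)|j|}\,n^{(r+1)/2}.
\]
As $r>1$, these terms contribute $O_p(n^{(r+1)/4})$ to the sum.

If $\tau_j<n^\gamma$, then $N_I\le4LN$ and \eqref{eq:volumetric} give $H_j\le n\log(1+2L/\tau_j)$. These terms contribute
\[
   O_p\big(\sqrt{n^{1+\gamma r}\log n}\big)=O_p\big(\sqrt{n^{1+(r-1)/4}\log n}\big)=O_p(n^{(r+1)/4}).
\]

The lemma now follows from \eqref{eq:chain}, since $L^{p-r}n^{(r+1)/2}=n^{(p+1)/2}$ for every $p>1$.
\end{proof}

We finish by repeated halving, as in \cite{Tal90}.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main} for $p>1$]
Write $D:=n^{(p+1)/2}$. Take $I$ from Lemma~\ref{lem:signs}, and choose signs $\sigma_i$ for which the supremum is at most its expectation. After negating all the signs if necessary, at least half of them equal $-1$. Give weight $1+\sigma_i$ to each $i\in I$, and weight $1$ to the other indices. By homogeneity, this is a $(3m/4)$-sparse $C\sqrt{D/m}$-approximation of $F$, where $C=C(p)$.

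The result is again a sum of $p$th powers of semi-norms. Repeat the step for as long as the number of terms exceeds $256C^2D/\e^2$. If the steps start from $m_1,m_2,\ldots,m_k$ terms, then $m_{j+1}\le\frac34m_j$, so their errors $\e_j=C\sqrt{D/m_j}$ satisfy
\[
   \sum_{j=1}^k\e_j\le\frac{C\sqrt{D/m_k}}{1-\sqrt{3/4}}\le\frac\e2 .
\]
The final sum lies between $(1-\e/2)F$ and $e^{\e/2}F\le(1+\e)F$.
\end{proof}

\section{Sums of norms}

We now prove Theorem~\ref{thm:one}. Its bound increases with $n$, so we may assume that $N:=N_1+\cdots+N_m$ is a norm on $\R^n$.

\subsection{A volume barrier}

For $v\in\R^m$, whose entries may have either sign, define
\[
   N_v:=\sum_{i=1}^mv_iN_i,\qquad
   W(v):=\{y\in\R^n:\langle y,x\rangle\le N_v(x)\ \ \forall x\in\R^n\},\qquad
   U(v):=\frac{\vol W(v)}{\vol W(\one)} .
\]
Let $\Omega$ be the open convex cone of those $v$ for which $N_v(x)>0$ for all $x\ne0$.

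The set $W(v)$ is compact and convex, and it is contained in $\|v\|_\infty W(\one)$. If $v\in\Omega$, it contains a neighborhood of $0$. If $N_v(x)\le0$ for some $x\neq0$, then $W(v)\subseteq x^\perp$, because $N_v$ is even. Hence $U(v)>0$ exactly when $v\in\Omega$. Since $W(v)+W(v')\subseteq W(v+v')$, the Brunn--Minkowski inequality gives
\begin{equation}\label{eq:bm}
   U(v+v')^{1/n}\ge U(v)^{1/n}+U(v')^{1/n},\qquad v,v'\in\Omega .
\end{equation}
As $U$ is homogeneous of degree $n$, the function $\log U$ is concave on $\Omega$.

The next lemma is the separate convexity used by Reis and Rothvoss \cite{RR26} for segments. For general convex sets, the inequality \eqref{eq:matheron} behind it goes back to Matheron \cite{Mat78}. We include a proof, using standard properties of mixed volumes \cite[Ch.~5]{Sch14}.

\begin{lemma}\label{lem:tangent}
The function $\log U$ is differentiable on $\Omega$. Its partial derivatives $a_i(v)$ are nonnegative, and
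\[
   U(v+te_i)\ge\big(1+ta_i(v)\big)U(v),\qquad\forall v\in\Omega,\ t\in\R .
\]
\end{lemma}

\begin{proof}
Let $K:=W(v)$, and let $C$ be the symmetric compact convex set whose support function $h_C$ is $N_i$. Put $S:=nV(K,\ldots,K,C)\ge0$, where $V$ denotes the mixed volume. Fix $t\ge0$.

We have $W(v+te_i)\supseteq K+tC$, and $\vol(K+tC)\ge\vol K+tS$ because all mixed volumes are nonnegative. We also have $W(v-te_i)\supseteq K\ominus tC:=\{y:y+tC\subseteq K\}$. We claim that
\begin{equation}\label{eq:matheron}
   \vol(K\ominus tC)\ge\vol K-tS .
\end{equation}

Suppose first that $K$ is a polytope, with facets $G_j$ and outer unit normals $\nu_j$. Choose $c_j\in C$ with $\langle c_j,\nu_j\rangle=h_C(\nu_j)$. Given $y\in K\setminus(K\ominus tC)$, let $t'\in[0,t)$ be maximal subject to $y+t'C\subseteq K$. Then $y+t'c_j\in G_j$ for some $j$. So $K\setminus(K\ominus tC)$ is covered by the prisms $G_j-[0,t]c_j$, whose volumes add up to $t\sum_j\vol_{n-1}(G_j)h_C(\nu_j)=tS$.

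For general $K$, take polytopes $K_k$ decreasing to $K$. Then $K_k\ominus tC$ decreases to $K\ominus tC$, and \eqref{eq:matheron} follows from the continuity of mixed volumes.

This proves the stated inequality with $a_i(v):=S/\vol K$. Letting $t\to0$ from both sides shows that every supergradient of the concave function $\log U$ at $v$ has $i$th coordinate $a_i(v)$. The supergradient is therefore unique, so $\log U$ is differentiable at $v$.
\end{proof}

For $w\in\R^m$, define the potential
\begin{equation}\label{eq:potential}
   \Psi(w):=\min\{u-\log U(u\one-w):u\in\R,\ u\one-w\in\Omega\}.
\end{equation}
The feasible values are those with $u>\max_{x\ne0}N_w(x)/N(x)$. As $u$ decreases to this threshold, the body $W(u\one-w)$ stays bounded while its width in some direction tends to $0$. As $u\to\infty$, we have $\log U(u\one-w)=O(\log u)$. So the objective tends to $+\infty$ at both ends, and the minimum is attained. Note that $\Psi(0)=n-n\log n$.

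\begin{lemma}\label{lem:step}
For each $w\in\R^m$ there is a probability vector $\pi(w)\in\R^m$ such that
\[
   \Psi(w+te_i)\le\Psi(w)-\log\big(1-t\pi_i(w)\big)
\]
for all $i\in[m]$ and all $t\in\R$ with $t\pi_i(w)<1$.
\end{lemma}

\begin{proof}
Let $u$ be a minimizer in \eqref{eq:potential}, and set $\pi_i(w):=a_i(u\one-w)$. The first-order condition in $u$ is $\sum_i\pi_i(w)=1$. By Lemma~\ref{lem:tangent},
\[
   U(u\one-w-te_i)\ge(1-t\pi_i(w))\,U(u\one-w)>0 .
\]
Thus the same $u$ is feasible for $w+te_i$, and it gives the stated bound.
\end{proof}

\subsection{Sparsification}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Set $T:=\lceil n(\sqrt5/\e+1/2)^2\rceil$, $s:=\sqrt{2.48\,n/T}$, and $\delta:=\tanh s$. Then
\[
   -\log(1\mp\delta)=\pm s+\log\cosh s\le\pm s+s^2/2 .
\]
Start from $w=0$ and perform the following step $T$ times. Since $\pi(w)$ and $\pi(-w)$ are probability vectors, some $i$ satisfies $\pi_i(-w)>0$ and $\pi_i(w)\le\pi_i(-w)$. Increase $w_i$ by $\delta/\pi_i(-w)$.

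By Lemma~\ref{lem:step}, each step increases $\Psi(w)$ by at most $s+s^2/2$, and $\Psi(-w)$ by at most $-s+s^2/2$. The final vector $w$ is nonnegative and has at most $T$ non-zero entries.

Let $u$ and $-\ell$ be minimizers in \eqref{eq:potential} for $w$ and $-w$, respectively. Then $\ell N\le N_w\le uN$. Put
\[
   \alpha:=\frac{U(u\one-w)^{1/n}}n,\qquad\beta:=\frac{U(w-\ell\one)^{1/n}}n,\qquad z:=\frac{u-\ell}{2n}.
\]
By \eqref{eq:bm}, we have $\alpha+\beta\le2z$. As $Ts^2/2=1.24\,n$, the bounds on the two potentials become
\begin{equation}\label{eq:twopot}
   u-n\log\alpha\le2.24\,n+Ts,\qquad-\ell-n\log\beta\le2.24\,n-Ts .
\end{equation}
Adding them and using $\alpha\beta\le z^2$ gives $z-\log z\le2.24$. Since $3.5-\log3.5>2.24$, it follows that $z\le3.5$. In particular, $u\le\ell+7n$ and $\beta\le7$.

The second inequality in \eqref{eq:twopot} now yields $\ell\ge Ts-4.2\,n$. Moreover, $Ts=\sqrt{2.48\,nT}\ge(3.5/\e+0.7)n$. Hence $\lambda:=\ell+3.5\,n$ is at least $3.5\,n/\e$, and
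\[
   |N_w-\lambda N|\le3.5\,nN\le\e\lambda N .
\]
So $w/\lambda$ is a $T$-sparse $\e$-approximation.
\end{proof}

\section{Lower bounds}

\subsection{A small set of sign vectors}

\begin{lemma}\label{lem:sigma}
Let $b,h\ge1$ be integers and $m=bh$. There is a set $\Sigma\subseteq\{-1,1\}^m$ with $\Sigma=-\Sigma$ and $|\Sigma|\le16h^42^b$ such that
\[
   \max_{\sigma\in\Sigma}\langle\sigma,v\rangle\ge\frac{\|v\|_1}{\sqrt{3h}},\qquad\forall v\in\R^m .
\]
When $h=1$, we have $\Sigma=\{-1,1\}^m$.
\end{lemma}

\begin{proof}
Take a field of characteristic two whose size lies in $[h,2h]$. Evaluate a uniformly random polynomial of degree at most $3$ at $h$ distinct points, and keep one bit of each value. This gives a vector $\bm\xi\in\{-1,1\}^h$ of $4$-wise independent uniform signs, taking at most $16h^4$ values.

For $a\in\R^h$, we have $\E\langle\bm\xi,a\rangle^2=\|a\|_2^2$ and $\E\langle\bm\xi,a\rangle^4\le3\|a\|_2^4$. By H\"older's inequality,
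\[
   \E|\langle\bm\xi,a\rangle|\ge\|a\|_2/\sqrt3\ge\|a\|_1/\sqrt{3h}.
\]
Let $\Sigma$ consist of the vectors $(\pm\xi,\ldots,\pm\xi)$, where $\xi$ is in the support of $\bm\xi$ and the $b$ signs are arbitrary. Splitting $v$ into blocks $v_1,\ldots,v_b\in\R^h$, we get
\[
   \max_{\sigma\in\Sigma}\langle\sigma,v\rangle=\max_\xi\sum_{k=1}^b|\langle\xi,v_k\rangle|
   \ge\sum_{k=1}^b\E|\langle\bm\xi,v_k\rangle|\ge\frac{\|v\|_1}{\sqrt{3h}} .\qedhere
\]
\end{proof}

\subsection{The construction}

We place a hard family of norms on each set of a polynomial design, of the kind used by Nisan and Wigderson \cite{NW94}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
If $d$ is bounded by a constant depending on $p$, then so is $1/\e$. In that case take $N_i(x)=|x_i|$ for $i\in[n]$, where all $n$ terms are needed.

Otherwise, replace $d$ by a prime in $[d/2,d]$. We may then assume that $d$ is a large prime and that $\e\ge e^{-d/8000}$. It suffices to construct an example on $\R^{d^2}$ that needs $\Omega_p(d^{p+1}/\e^2)$ terms. Indeed, we can place $\lfloor n/d^2\rfloor$ copies on disjoint sets of coordinates, and an $\e$-approximation of their sum restricts to an $\e$-approximation of each copy.

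\emph{Norms on one block.}
Set
\[
   t:=\lceil p\rceil,\qquad b:=\lfloor d/2000\rfloor,\qquad h:=\max\big(1,\lfloor1/(25\e^2)\rfloor\big),\qquad m:=bh,
\]
and take $\Sigma$ from Lemma~\ref{lem:sigma}. Since $h\le e^{d/4000}$ and $d$ is large, $|\Sigma|\le\frac12e^{d/512}$.

A uniformly random vector in $\{-1,1\}^d$ has inner product exceeding $d/16$ in absolute value with a given sign vector with probability at most $2e^{-d/512}$. So we can greedily choose vectors $u_\sigma\in\{-1,1\}^d$, for $\sigma\in\Sigma$, with
\[
   |\langle u_\sigma,u_{\sigma'}\rangle|\le d/16,\qquad\sigma\ne\sigma' .
\]
For $z\in\R^d$, let $\|z\|_{(t)}$ be the sum of the $t$ largest absolute values of its coordinates. For $j\in[m]$, define
\[
   \phi_j(z):=\frac1d\max\Big\{\frac{\|z\|_1}{16},\ \|z\|_{(t)},\ \max_{\sigma\in\Sigma:\,\sigma_j=1}|\langle u_\sigma,z\rangle|\Big\}.
\]
This is a maximum of absolute values of at most $2^d+3^d\le4^d$ linear forms. Since $t\le d/16$, it has the following two properties:
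\begin{gather}
   \phi_j(u_\sigma)=1\ \text{ if }\sigma_j=1,\qquad\phi_j(u_\sigma)=1/16\ \text{ if }\sigma_j=-1;\label{eq:own}\\
   \phi_j(z)=\|z\|_1/d\ \text{ if $z$ has at most $t$ non-zero coordinates}.\label{eq:cross}
\end{gather}

\emph{Arranging the blocks.}
Index the coordinates of $\R^{d^2}$ by $\F_d\times\F_d$. Let $\mathcal P$ be any set of $\lfloor(d/(16t))^p\rfloor$ distinct polynomials over $\F_d$ of degree less than $t$. Such a set exists because there are $d^t\ge d^p$ of these polynomials. For $P\in\mathcal P$, write $x_P:=(x_{a,P(a)})_{a\in\F_d}\in\R^d$. Our semi-norms are
\[
   N_{P,j}(x):=\phi_j(x_P),\qquad P\in\mathcal P,\ j\in[m].
\]
Put $F:=\sum_{P,j}N_{P,j}^p$ and $F_w:=\sum_{P,j}w_{P,j}N_{P,j}^p$. We show that every $\e$-approximation $F_w$ of $F$ has at least $m|\mathcal P|/2$ non-zero weights. This suffices, because $m|\mathcal P|\gtrsim_pd^{p+1}/\e^2$.

\emph{No block can lose half its terms.}
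Suppose, to the contrary, that for some $P$ more than $m/2$ of the weights $w_{P,j}$ vanish. For $\sigma\in\Sigma$, let $x^\sigma$ be the vector supported on the graph of $P$ with $x^\sigma_P=u_\sigma$.

The graph of any other $Q\in\mathcal P$ meets the graph of $P$ in fewer than $t$ points. By \eqref{eq:cross}, the value $N_{Q,j}(x^\sigma)$ is at most $t/d$ and \emph{does not depend on $\sigma$}. Therefore
\begin{equation}\label{eq:split}
   F(x^\sigma)=\sum_{j=1}^m\phi_j(u_\sigma)^p+Y,\qquad
   F_w(x^\sigma)=\sum_{j=1}^mw_{P,j}\phi_j(u_\sigma)^p+Y_w,
\end{equation}
where $Y$ and $Y_w$ are independent of $\sigma$, and $0\le Y\le m|\mathcal P|(t/d)^p\le m/16$.

Assume first that $\e\le1/5$, so that $\e\le1/(5\sqrt h)$. The vector $v_j:=w_{P,j}-1$ has $\|v\|_1\ge m/2$. By Lemma~\ref{lem:sigma}, some $\sigma\in\Sigma$ satisfies $\langle\sigma,v\rangle\ge m/(2\sqrt{3h})$. From \eqref{eq:own} and \eqref{eq:split},
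\[
   (F_w-F)(x^\sigma)-(F_w-F)(x^{-\sigma})=(1-16^{-p})\langle\sigma,v\rangle\ge\frac{15\,m}{32\sqrt{3h}} .
\]
On the other hand, the left side is at most
\[
   \e\big(F(x^\sigma)+F(x^{-\sigma})\big)=\e\big((1+16^{-p})m+2Y\big)\le\frac{19}{16}\,\e m .
\]
Thus $\e\ge15/(38\sqrt{3h})>1/(5\sqrt h)$, a contradiction.

Assume now that $1/5<\e\le1/2$. Then $h=1$ and $\Sigma=\{-1,1\}^m$. Let $\sigma_j=1$ exactly when $w_{P,j}=0$, and let $\sigma'=-\one$. By \eqref{eq:own} and \eqref{eq:split}, we have $F_w(x^\sigma)=F_w(x^{\sigma'})$, while $F(x^\sigma)\ge m/2$ and $F(x^{\sigma'})\le m/8$. The approximation guarantee then forces $m/4\le F_w(x^\sigma)\le3m/16$, which is again a contradiction.
\end{proof}

\begin{thebibliography}{JLLS23}

\bibitem[ALO15]{ALO15}
Z.~Allen-Zhu, Z.~Liao, and L.~Orecchia.
Spectral sparsification and regret minimization beyond matrix multiplicative updates.
In \emph{STOC}, 2015.

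\bibitem[BBC+26]{BBC26}
A.~Basu, J.~Brakensiek, Y.~Chen, A.~Putterman, V.~Reis, and Z.~Zhang.
Optimal sparsifiers for Minkowski sums and sums of seminorms.
ECCC Report TR26-132, 2026.

\bibitem[BCL94]{BCL94}
K.~Ball, E.~A. Carlen, and E.~H. Lieb.
Sharp uniform convexity and smoothness inequalities for trace norms.
\emph{Invent. Math.}, 115, 1994.

\bibitem[Bor74]{Bor74}
C.~Borell.
Convex measures on locally convex spaces.
\emph{Ark. Mat.}, 12, 1974.

\bibitem[BSS12]{BSS12}
J.~Batson, D.~A. Spielman, and N.~Srivastava.
Twice-Ramanujan sparsifiers.
\emph{SIAM J. Comput.}, 41, 2012.

\bibitem[DK26]{DK26}
F.~Dai and E.~Kosov.
Empirical approximation of $L_p$ norms for $p\in(0,2)$.
arXiv:2611.05930, 2026.

\bibitem[JLLS23]{JLLS23}
A.~Jambulapati, J.~R. Lee, Y.~P. Liu, and A.~Sidford.
Sparsifying sums of norms.
In \emph{FOCS}, 2023. arXiv:2305.09049.

\bibitem[Lew78]{Lew78}
D.~R. Lewis.
Finite dimensional subspaces of $L_p$.
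\emph{Studia Math.}, 63, 1978.

\bibitem[LT91]{LT91}
M.~Ledoux and M.~Talagrand.
\emph{Probability in Banach Spaces}.
Springer, 1991.

\bibitem[LZ26]{LZ26}
C.~Liu and Y.~Zhang.
Rank-independent spectral hypergraph sparsification via global-dictionary chaining.
arXiv:2607.09074, 2026.

\bibitem[Mat78]{Mat78}
G.~Matheron.
La formule de Steiner pour les \'erosions.
\emph{J. Appl. Probab.}, 15, 1978.

\bibitem[MO25]{MO25}
N.~S. Manoj and M.~Ovsiankin.
The change-of-measure method, block Lewis weights, and approximating matrix block norms.
In \emph{SODA}, 2025.

\bibitem[NW94]{NW94}
N.~Nisan and A.~Wigderson.
Hardness vs randomness.
\emph{J. Comput. System Sci.}, 49, 1994.

\bibitem[RR26]{RR26}
V.~Reis and T.~Rothvoss.
Linear-size $\ell_1$ sparsifiers.
arXiv:2606.28147, 2026.

\bibitem[Sch14]{Sch14}
R.~Schneider.
\emph{Convex Bodies: The Brunn--Minkowski Theory}, second edition.
Cambridge University Press, 2014.

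\bibitem[Tal90]{Tal90}
M.~Talagrand.
Embedding subspaces of $L_1$ into $\ell_1^N$.
\emph{Proc. Amer. Math. Soc.}, 108, 1990.

\end{thebibliography}

\end{document}
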